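\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ang}[1]{\langle #1\rangle}

\title[The number of hypergraphs with hereditary properties]
{The Number and Typical Structure of Hypergraphs with Hereditary Properties:
The Second-Order Term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

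\begin{abstract}
Erd\H{o}s, Frankl and R\"odl (1986) counted the graphs with a forbidden
subgraph up to a factor $2^{o(n^2)}$. Their theorem was carried over to
$k$-uniform hypergraphs by Nagle, R\"odl and Schacht (2006), and to hereditary
properties of colored hypergraphs by Ishigami (2007), with error $o(n^k)$ in the
exponent. For a forbidden hypergraph, the container method gives an error
$n^{k-\varepsilon}$, but $\varepsilon$ tends to $0$ for large cliques.
We show that, for every hereditary property with finitely many forbidden
subgraphs, the counting problem and the extremal problem have the same
second-order exponent, down to the order $n^{k-1}$. In particular, for all
$\ell>k\ge2$ the number of $K_\ell^{(k)}$-free hypergraphs on $n$ vertices is
$$2^{\ex(n,K_\ell^{(k)})+O(n^{k-1}\operatorname{polylog}n)},$$
and almost all of them are subgraphs of a $K_\ell^{(k)}$-free hypergraph with
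$\ex(n,K_\ell^{(k)})-O(n^{k-1}\operatorname{polylog}n)$ edges. No knowledge of
the Tur\'an density or of the extremal hypergraphs is needed. The same holds for
every finite forbidden family that defines a property closed under blow-ups, and
in this generality the exponent $k-1$ is best possible.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notation and statement of the main results}
Fix an integer $k\ge2$ and a set $C$ of $c\ge2$ colors. Logarithms are to base
$2$. We write $[n]=\{1,\dots,n\}$, $N=\binom nk$ and $x_+=\max\{x,0\}$.

A {\bf $(k,C)$-graph} on $V$ is a map $G:\binom Vk\to C$. Ordinary $k$-graphs are
the case $C=\{0,1\}$, the edges being the $k$-sets of color $1$. A {\bf property}
$\cP$ is an isomorphism-closed class of $(k,C)$-graphs, and $\cP_n$ is the set of
its members on $[n]$. We always assume $\cP_n\ne\emptyset$ for all $n$. A property
is {\bf hereditary} if it is preserved by deleting vertices.

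A {\bf pattern} is a finite vertex set together with a coloring of a nonempty
collection of its $k$-subsets. Its {\bf copies} on $V$ are its images under
injections into $V$, and $G$ {\bf contains} a copy if $G$ extends that partial
coloring. We call $\cP$ {\bf finitely defined} if it consists of all
$(k,C)$-graphs that contain no copy of any pattern from a given finite list. We
then denote by $h$ the largest number of vertices, and by $r$ the largest number
of colored $k$-sets, in a pattern of the list. This covers every hereditary
property with finitely many forbidden induced subgraphs, with $r\le\binom hk$. It
also covers the $k$-graphs with no (not necessarily induced) copy of $H$, with
$r$ the number of edges of $H$.

A {\bf template} on $V$ assigns to each $e\in\binom Vk$ a nonempty list
$A(e)\subset C$. Put
$$\ang A=\{G: G(e)\in A(e)\text{ for all }e\},\qquad
\Ent(A)=\log|\ang A|=\sum_e\log|A(e)|.$$
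The template is {\bf good} if $\ang A\subset\cP$. For $m\ge k$ let
$$\pi_m=\pi_m(\cP)=\max\Bigl\{\Ent(A)\Big/\binom mk:\ A\text{ is a good template on }[m]\Bigr\},$$
and put $\pi_m=\log c$ for $0\le m<k$. For hereditary $\cP$, averaging over vertex
deletions shows that $\pi_m$ is non-increasing, and we write $\pi=\pi(\cP)$ for its
limit. If $\cP$ is the class of $\cH$-free $k$-graphs, then $\pi_nN$ is the Tur\'an
number $\ex(n,\cH)$ and $\pi$ is the Tur\'an density.

Ishigami \cite{I07} proved that $\log|\cP_n|=(\pi+o(1))N$ for every hereditary
property. Our main result bounds the error by the extremal function itself, at a
scale that is only polylogarithmically smaller than $n$.

\begin{thm}[Main Theorem]\label{thm:main}
There is a constant $B=B(k,c,r)$ such that for every finitely defined property
$\cP$, every $n\ge k$ and every integer $M$ with $1\le M\le n/(B\log^{r+1}n)$,
$$\pi_n\le\frac{\log|\cP_n|}{N}\le\frac1M\sum_{m=0}^{M-1}\pi_m+\frac1n .$$
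\end{thm}

For large $n$, take $M=\lfloor n/(B\log^{r+1}n)\rfloor$ and define
\begin{equation}\label{eq:Delta}
\Delta_n=N\Bigl(\frac1M\sum_{m=0}^{M-1}(\pi_m-\pi)+\frac1n\Bigr).
\end{equation}
The theorem then gives
\begin{equation}\label{eq:sandwich}
\pi N\le\pi_nN\le\log|\cP_n|\le\pi N+\Delta_n .
\end{equation}
If $\pi_m=\pi+O(m^{-\alpha})$ with $0<\alpha\le1$, then \eqref{eq:Delta} yields
\begin{equation}\label{eq:alpha}
\Delta_n=O(n^{k-\alpha}\log^{r+2}n).
\end{equation}
Hence the two problems have the same second-order exponent.

\begin{cor}\label{cor:exponent}
Let $\cP$ be finitely defined and let $0<\alpha\le1$. Then
$\log|\cP_n|\le\pi N+n^{k-\alpha+o(1)}$ if and only if
$\pi_nN\le\pi N+n^{k-\alpha+o(1)}$.
\end{cor}

The second theorem describes typical members with the same accuracy.

\begin{thm}[Structure Theorem]\label{thm:structure}
There is a constant $B'=B'(k,c,r,h)$ such that the following hold for every
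finitely defined property $\cP$, all large $n$ and all $D\ge\Delta_n$.
\begin{enumerate}
\item[(i)] All but at most $2^{-D}|\cP_n|$ members of $\cP_n$ lie in $\ang A$ for
some good template $A$ with $\Ent(A)\ge\pi_nN-B'D\log^rn$.
\item[(ii)] At most $2^{B'D\log n}$ good templates $A$ on $[n]$ have
$\Ent(A)\ge\pi_nN-D$.
\end{enumerate}
\end{thm}

A {\bf blow-up} of a $k$-graph replaces each vertex by a set of vertices and each
edge by all transversals of the corresponding $k$ sets. Call a family $\cH$ of
$k$-graphs {\bf blow-up invariant} if all blow-ups of $\cH$-free $k$-graphs are
$\cH$-free. This holds for $\cH=\{H\}$ whenever $H$ {\bf covers pairs}, that is,
any two of its vertices lie in a common edge. Every clique $K_\ell^{(k)}$ covers
pairs, and so does almost every $k$-graph when $k\ge3$.

\begin{cor}\label{cor:cliques}
Let $\cH$ be a finite blow-up invariant family of $k$-graphs, each with at least
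one and at most $r$ edges. Then the following hold on the vertex set $[n]$, for
large $n$.
\begin{enumerate}
\item[(a)] The number of $\cH$-free $k$-graphs is
$2^{\ex(n,\cH)+O(n^{k-1}\log^{r+2}n)}$.
\item[(b)] There is a collection of $2^{O(n^{k-1}\log^{2r+3}n)}$ $\cH$-free
$k$-graphs, each with $\ex(n,\cH)-O(n^{k-1}\log^{2r+2}n)$ edges, such that all but
a $2^{-n^{k-1}}$ fraction of the $\cH$-free $k$-graphs are subgraphs of a member
of the collection.
\item[(c)] The number of $\cH$-free $k$-graphs with exactly $\ex(n,\cH)$ edges is
at most $2^{O(n^{k-1}\log^{r+3}n)}$.
\end{enumerate}
\end{cor}

For example, there are $2^{\ex(n,K_4^{(3)})+O(n^2\log^6n)}$ tetrahedron-free triple
systems on $[n]$, although the Tur\'an density of the tetrahedron is unknown.
These results are optimal apart from the power of the logarithm.

\begin{prop}\label{prop:sharp}
\leavevmode
\begin{enumerate}
\item[(i)] For each $k\ge3$ there is a finite blow-up invariant family $\cH$, of
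positive Tur\'an density, for which the number of $\cH$-free $k$-graphs on $[n]$
is at least $2^{\ex(n,\cH)+\Omega(n^{k-1}\log n)}$.
\item[(ii)] For each $k\ge2$ there is a finitely defined property with three
colors such that $\pi_m=1+O(1/m)$ and
$\log|\cP_n|\ge\pi_nN+\Omega(n^{k-1}\log^2n)$.
\end{enumerate}
\end{prop}

We do not know the best power of the logarithm. Nor do we know whether the order
$n^{k-1}$ is attained by cliques when $k\ge3$.

\subsection{Basic remarks}
The lower bound in Theorem \ref{thm:main} follows by counting the members of an
extremal good template.

To deduce Corollary \ref{cor:cliques}, let $A$ be an extremal good template on
$[m]$, where $m\ge k$. Replace each vertex by $s$ copies. Give a $k$-set that meets
$k$ different classes the list of its projection, and give every other $k$-set the
list $\{0\}$. The new template is good, since each of its members is a subgraph of
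a blow-up of the $\cH$-free $k$-graph $\{e:1\in A(e)\}$. Letting $s\to\infty$, we get
\begin{equation}\label{eq:blowup}
\pi\ge\pi_m\prod_{i=0}^{k-1}\Bigl(1-\frac im\Bigr),\qquad\text{so}\qquad
\pi_m=\pi+O(1/m).
\end{equation}
Thus \eqref{eq:alpha} holds with $\alpha=1$, which proves (a). An $\cH$-free
$k$-graph gives a good template, with lists $\{0,1\}$ on its edges and $\{0\}$
elsewhere, whose entropy is its number of edges. Conversely, a good template $A$
gives the $\cH$-free $k$-graph $\{e:1\in A(e)\}$, which has at least $\Ent(A)$ edges
and contains every member of $\ang A$. So (b) and (c) follow from
Theorem \ref{thm:structure}.

The same argument works for colored and induced problems. Suppose that $C$ has a
color $0$ such that, in each forbidden pattern, any two vertices lie in a $k$-set
that is colored with a color other than $0$. A forbidden copy in the blown-up
template has at most one vertex in each class, so it projects to a forbidden copy
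in $A$. Hence \eqref{eq:blowup} holds again. In particular
$\Delta_n=O(n^{k-1}\operatorname{polylog}n)$ for the $k$-graphs with no
\emph{induced} copy of a given $H$ that covers pairs.

Theorem \ref{thm:main} also contains the theorem of \cite{I07}. Let $\cP$ be any
hereditary property, and let $\mathcal Q\supset\cP$ be obtained by forbidding the
$h$-vertex $(k,C)$-graphs that are not in $\cP$. By \eqref{eq:sandwich},
$$\limsup_{n\to\infty}\frac{\log|\cP_n|}N\le\pi(\mathcal Q)\le\pi_h(\mathcal Q)=\pi_h(\cP),$$
and we may let $h\to\infty$.

\subsection{A brief history of the error term}
\subsubsection{Monotone properties for graphs}
The estimate $2^{\ex(n,H)+o(n^2)}$ is due to Erd\H{o}s, Kleitman and Rothschild
\cite{EKR} for cliques and to Erd\H{o}s, Frankl and R\"odl \cite{EFR} in general.
Kolaitis, Pr\"omel and Rothschild \cite{KPR} proved that almost all
$K_{\ell+1}$-free graphs are $\ell$-partite, so the error for cliques is linear in
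$n$. Balogh, Bollob\'as and Simonovits \cite{BBS} obtained the error
$O(n^{2-\gamma})$ for every forbidden family and described $\gamma$ through related
extremal problems. Corollary \ref{cor:exponent} is a hypergraph counterpart of
\cite{BBS}, and Corollary \ref{cor:cliques}(b) is an approximate counterpart of
\cite{KPR}. The proofs for graphs use the structure of the Tur\'an graph.

\subsubsection{Hereditary properties for graphs}
The leading term was found by Pr\"omel and Steger \cite{PS} for one forbidden
induced subgraph, and by Alekseev \cite{A} and Bollob\'as and Thomason \cite{BT}
in general. Alon, Balogh, Bollob\'as and Morris \cite{ABBM} reduced the error to
$O(n^{2-\varepsilon})$.

\subsubsection{Monotone properties for hypergraphs}
Nagle and R\"odl \cite{NR}, for $k=3$, and Nagle, R\"odl and Schacht \cite{NRS}
obtained the error $o(n^k)$ from hypergraph regularity. The container theorems of
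Balogh, Morris and Samotij \cite{BMS} and Saxton and Thomason \cite{ST} permit a
power saving. The logarithm of the number of containers is bounded there by
$O(n^{k-1/m(H)}\log n)$, where $m(H)$ is the maximum of $(e(H')-1)/(v(H')-k)$ over
subgraphs $H'$ with at least two edges. This route therefore stops at the exponent
$8/3$ for the tetrahedron, and at
$$k-\frac{\ell-k}{\binom\ell k-1}$$
for $K_\ell^{(k)}$, which tends to $k$ as $\ell$ grows. Sharper results are known
for certain hypergraphs whose Tur\'an problem is solved and stable; see Person and
Schacht \cite{PeS} and Balogh and Mubayi \cite{BM}. That approach is not available
for cliques. Indeed, Kostochka \cite{K} showed that if Tur\'an's conjecture on the
tetrahedron is true, then it has exponentially many non-isomorphic extremal
examples.

\subsubsection{Hereditary properties for hypergraphs}
The error $o(n^k)$ was obtained by Kohayakawa, Nagle and R\"odl \cite{KNR} for
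$k=3$, and by Ishigami \cite{I07} and Dotson and Nagle \cite{DN} for all $k$. Terry
\cite{T} and Falgas-Ravry, O'Connell and Uzzell \cite{FOU} developed general
container frameworks for such results. Balogh, Clemen and Mattos \cite{BCM} proved
the bound $2^{O(n^{k-1}\log n)}$ for a class of properties with $\pi=0$, defined by
forbidden numbers of induced edges.

\subsection{The entropy method}
Let $b(t)$ be the entropy of the color of one $k$-set in a random member of
$\cP_n$, after we have seen how it is attached to $t$ further vertices. We prove
that, up to a negligible term,
\begin{equation}\label{eq:idea}
b(t)\le\pi_m+O(\log^rn)\,\bigl(b(t)-b(t+m)\bigr).
\end{equation}
Thus any excess of $b(t)$ over $\pi_m$ decays geometrically, and it has disappeared
once $t\ge m\operatorname{polylog}n$.

Conditioning on a few vertices or coordinates to gain approximate independence is
a known idea; see the survey \cite{S}. The closest uses are those of Kozma,
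Meyerovitch, Peled and Samotij \cite{KMPS} for the metric polytope and of Kozma and
Samotij \cite{KS} for lower tails. The coordinate-by-coordinate coupling that we
use is in the style of Marton \cite{M}. Our main step is
Lemma \ref{lem:main}. It produces a template with no forbidden copy at all, at a
cost that is \emph{linear} in the information lost. We therefore need no
supersaturation or removal lemma, and we avoid the square root in Pinsker's
inequality. This is what allows $m$ to be nearly as large as $t$ in
\eqref{eq:idea}.

\section{Preliminary Lemmas and Statement of the Main Lemma}

We write $\HH$ for Shannon entropy. For distributions $p,q$ on $C$ put
$$d(p,q)=\sum_{a\in C}\bigl(\sqrt{p(a)}-\sqrt{q(a)}\bigr)^2 .$$

\begin{lem}\label{lem:hell}
For distributions $p,q,u$ on $C$ we have $d(p,q)\le2d(p,u)+2d(u,q)$ and
$$\sum_a\bigl(p(a)/2-q(a)\bigr)_+\le d(p,q)\le\sum_aq(a)\log\frac{q(a)}{p(a)} .$$
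\end{lem}

\begin{proof}
The first inequality holds because $\sqrt d$ is a Euclidean distance. The second
follows from $(\sqrt x-\sqrt y)^2-(x/2-y)=(\sqrt x-2\sqrt y)^2/2$. For the third,
$\ln x\le x-1$ gives
$$\sum_aq(a)\ln\frac{q(a)}{p(a)}\ge2\sum_a\bigl(q(a)-\sqrt{p(a)q(a)}\bigr)=d(p,q),$$
and passing to base $2$ only increases the left side.
\end{proof}

\begin{setup}\label{setup}
Let $E$ be a finite set. Let $\Phi$ be a family of partial maps from $E$ to $C$,
each with a nonempty domain of size at most $r$. A map $X:E\to C$ is {\bf legal}
if it extends no member of $\Phi$. Let $U_{e,a}$ ($e\in E$, $a\in C$) be independent
uniform variables in $[0,1)$, independent of all other random objects. For a
distribution $p$ on $C$ and a real $K\ge c$, define the random list
$$S_e(p,K)=\{a\in C: U_{e,a}<Kp(a)\}.$$
It is never empty, since some color has probability at least $1/c$.
\end{setup}

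In the applications, $E$ is the set of $k$-subsets of a vertex set and $\Phi$ is
the set of forbidden copies on it. The next lemma says that lists of this kind
capture the entropy of $p$ with an exponentially small error.

\begin{lem}\label{lem:list}
$\Ex\log|S_e(p,K)|\ge\HH(p)-3c\,2^{-K/c^2}$.
\end{lem}

\begin{proof}
Let $j\ge1$ be the number of colors with $p(a)\ge1/K$, and let $\rho$ be the total
probability of the other colors. The $j$ colors are always in the list, so we may
assume $\rho>0$. One of the other colors has probability at least $\rho/c$, and it
is in the list with probability at least $K\rho/c$. Since $\log(1+1/j)\ge1/j\ge1/c$,
$$\Ex\log|S_e(p,K)|\ge\log j+K\rho/c^2 .$$
The binary entropy of $\rho$ is at most $\rho\log(3/\rho)$, so
$\HH(p)\le\log j+\rho\log(3c/\rho)$. With $\kappa=3c\,2^{-K/c^2}$, we conclude that
$\HH(p)-\Ex\log|S_e(p,K)|\le\rho\log(\kappa/\rho)\le\kappa$.
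\end{proof}

\begin{df}
Let $X$ be legal, and let $A$ be a system of lists with $X(e)\in A(e)\subset C$ for
all $e\in E$. A {\bf conflict} is a $\varphi\in\Phi$ with $\varphi(e)\in A(e)$ for
all $e\in\dom\varphi$. Its {\bf core} is $\{e\in\dom\varphi:\varphi(e)\ne X(e)\}$,
which is nonempty because $X$ is legal. Let $\nu(X,A)$ be the largest number of
conflicts with pairwise disjoint cores.
\end{df}

\begin{lem}\label{lem:prune}
There are lists $A'$ with no conflict such that $X(e)\in A'(e)\subset A(e)$ for all
$e$ and $\sum_e\log|A'(e)|\ge\sum_e\log|A(e)|-r\nu(X,A)\log c$.
\end{lem}

\begin{proof}
Take a largest family of conflicts with disjoint cores. On the union of these
cores, which has at most $r\nu(X,A)$ elements, replace $A(e)$ by $\{X(e)\}$. The
core of a remaining conflict would avoid this union, contradicting maximality.
\end{proof}

\begin{lem}[Main Lemma]\label{lem:main}
In Setup \ref{setup}, let $X$ be a random legal map, and let $q_e$ be the
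conditional distribution of $X(e)$ given $X|_{E\setminus\{e\}}$. Let $p_e$
$(e\in E)$ be fixed distributions on $C$, let $K\ge c$, and put
$A(e)=\{X(e)\}\cup S_e(p_e,K)$. Then
$$\Ex\,\nu(X,A)\le(4K)^r\sum_{e\in E}\Ex\,d(p_e,q_e).$$
\end{lem}

We first deduce the two theorems. The Main Lemma is proved in
Section \ref{sec:mainlemma}.

\section{Proofs of the Theorems}

\subsection{Proof of Theorem \ref{thm:main}}
Let $G$ be a random member of $\cP_n$ whose distribution is invariant under
permutations of $[n]$. For a $k$-set $e$ and a set $T\subset[n]\setminus e$, let
$p_{e,T}$ be the conditional distribution of $G(e)$ given the colors of all
$k$-subsets of $e\cup T$ other than $e$. By symmetry,
$$b(t)=\Ex\,\HH(p_{e,T})\qquad(|T|=t,\ 0\le t\le n-k)$$
depends only on $t$. It is a conditional entropy, so it is non-increasing in $t$
and lies in $[0,\log c]$. For $T\subset T'\subset[n]\setminus e$, the expected
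relative entropy of $p_{e,T'}$ from $p_{e,T}$ equals $b(|T|)-b(|T'|)$. Hence
Lemma \ref{lem:hell} gives
\begin{equation}\label{eq:info}
\Ex\,d(p_{e,T},p_{e,T'})\le b(|T|)-b(|T'|).
\end{equation}

Reveal the colors of the $k$-sets in increasing order of their smallest vertex.
If $\min e=t+1$, then every $k$-subset of $e\cup[t]$ other than $e$ is revealed
before $e$. By the chain rule,
\begin{equation}\label{eq:chain}
\HH(G)\le\sum_{t=0}^{n-k}w_t\,b(t),\qquad\text{where } w_t=\binom{n-t-1}{k-1}.
\end{equation}
Note that $\sum_tw_t=N$ and $w_t\le w_0=kN/n$.

We set the parameters
$$K=\lceil c^2\log(6cn)\rceil,\qquad \Lambda=r(4K)^r\log c,\qquad
L=\lceil\Lambda\ln(2n\log c)\rceil,$$
and choose $B=B(k,c,r)$ so that $kL\le B\log^{r+1}n$ for all $n\ge2$. By
Lemma \ref{lem:list},
\begin{equation}\label{eq:list}
\Ex\log|S_e(p_{e,T},K)|\ge b(|T|)-\frac1{2n}.
\end{equation}

\begin{claim}\label{cl:profile}
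For $0\le t\le n-k$ we have $b(t)\le\pi_{\lfloor t/L\rfloor}+1/n$.
\end{claim}

The claim gives the theorem as follows. Choose a random $\tau$ with
$\Prob[\tau=t]=w_t/N$. Then $\lfloor\tau/L\rfloor$ takes each value with probability
at most $kL/n\le1/M$. As $\pi_m$ is non-increasing,
\begin{equation}\label{eq:average}
\frac1N\sum_tw_t\,\pi_{\lfloor t/L\rfloor}\le\frac1M\sum_{m=0}^{M-1}\pi_m .
\end{equation}
Now take $G$ uniform on $\cP_n$, so that $\HH(G)=\log|\cP_n|$, and combine
\eqref{eq:chain}, Claim \ref{cl:profile} and \eqref{eq:average}.\qed

\begin{proof}[Proof of Claim \ref{cl:profile}]
Let $T,W\subset[n]$ be disjoint, with $|T|=s$ and $|W|=m\ge k$. For $K'\ge c$,
consider the random template on $W$ given by
$$A_{T,W,K'}(e)=\{G(e)\}\cup S_e(p_{e,T},K').$$
Condition on the colors of all $k$-subsets of $T\cup W$ that meet $T$. This fixes
$p_{e,T}$ for every $e\in\binom Wk$. Apply Lemma \ref{lem:main} in the conditional
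space, with $X$ the restriction $G[W]$ of $G$ to $W$. The distribution $q_e$ of that
lemma is $p_{e,(T\cup W)\setminus e}$. Averaging over the conditioning and using
\eqref{eq:info}, we obtain
\begin{equation}\label{eq:nu}
\Ex\,\nu(G[W],A_{T,W,K'})\le(4K')^r\binom mk\bigl(b(s)-b(s+m-k)\bigr).
\end{equation}

Take $K'=K$. Lemma \ref{lem:prune} turns $A_{T,W,K}$ into a good template on $W$,
whose entropy is at most $\pi_m\binom mk$. By \eqref{eq:list} and \eqref{eq:nu},
$$b(s)-\frac1{2n}-\Lambda\bigl(b(s)-b(s+m-k)\bigr)\le\pi_m\qquad(s+m\le n).$$
In terms of the non-increasing function $u(s)=b(s)-\pi_m-1/(2n)$, this reads
\begin{equation}\label{eq:contract}
u(s+m-k)\le(1-1/\Lambda)\,u(s).
\end{equation}

Now let $m=\lfloor t/L\rfloor$. If $m<k$, the claim is trivial. Otherwise
$Lm\le t\le n-k$, and \eqref{eq:contract} gives $u((i+1)m)\le(1-1/\Lambda)u(im)$ for
$0\le i<L$. Therefore
$$u(t)\le u(Lm)\le(1-1/\Lambda)^L\log c\le\frac1{2n},$$
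as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}}
Implicit constants in this subsection depend only on $k,c,r,h$.

\begin{proof}[Proof of part (i)]
Let $\mathcal B$ be the set of members of $\cP_n$ that lie in no good template of
entropy at least $\pi_nN-B'D\log^rn$. Suppose that $|\mathcal B|>2^{-D}|\cP_n|$. The
set $\mathcal B$ is invariant under permutations of $[n]$, so everything in the
previous subsection applies to a uniformly random $G\in\mathcal B$. Moreover
$\HH(G)\ge\pi N-D$.

We first show that $b$ is nearly constant in a middle range. By
Claim \ref{cl:profile} and \eqref{eq:average},
$\sum_tw_t(b(t)-\pi)_+\le\Delta_n\le D$. Together with \eqref{eq:chain}, this gives
$\sum_tw_t(\pi-b(t))_+\le2D$. If $\lfloor n/(4h)\rfloor\le t\le n/2$, then both
$$\sum_{s\le t}w_s=N-\binom{n-t-1}k\qquad\text{and}\qquad\sum_{s\ge t}w_s=\binom{n-t}k$$
are at least $\gamma N$, for a constant $\gamma=\gamma(k,h)\in(0,1)$. Since $b$ is
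non-increasing,
\begin{equation}\label{eq:flat}
|b(t)-\pi|\le\eta:=\frac{2D}{\gamma N}\qquad\text{for }\lfloor n/(4h)\rfloor\le t\le n/2 .
\end{equation}
Note that $\eta\ge1/n$, because $D\ge\Delta_n\ge N/n$.

Split $[n]$ into $4h$ parts $V_1,\dots,V_{4h}$ whose sizes differ by at most one.
As $h\ge k\ge2$ and $n$ is large, any $h+1$ parts have at most $n/2$ vertices in
total. Call $j$ {\bf admissible} for a $k$-set $e$ if $V_j\cap e=\emptyset$, and
then write $p_e^j=p_{e,V_j}$. Every $e$ has an admissible index. Define a template
on all of $[n]$ by
$$A(e)=\{G(e)\}\cup\bigcap_{j\text{ admissible for }e}S_e(p_e^j,2K).$$

\emph{The entropy of $A$.}
Fix $e$ and an admissible $i$. For any other admissible $j$, compare both $p_e^i$
and $p_e^j$ with $p_{e,V_i\cup V_j}$. By Lemma \ref{lem:hell}, \eqref{eq:info} and
\eqref{eq:flat}, we have $\Ex\,d(p_e^i,p_e^j)\le8\eta$. A color $a$ lies in
$S_e(p_e^i,K)\setminus S_e(p_e^j,2K)$ only if $2Kp_e^j(a)\le U_{e,a}<Kp_e^i(a)$.
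Hence, by Lemma \ref{lem:hell} again,
$$\Prob\bigl[S_e(p_e^i,K)\not\subset A(e)\bigr]
\le2K\sum_j\Ex\sum_a\bigl(p_e^i(a)/2-p_e^j(a)\bigr)_+\le64hK\eta .$$
With \eqref{eq:list} and \eqref{eq:flat}, this gives
$\Ex\log|A(e)|\ge\pi-O(K\eta)$.

\emph{The conflicts of $A$.}
The vertices of a conflict lie in the union $W$ of some $h$ parts. For each such
$W$, fix a part $V_j$ disjoint from $W$. Then $j$ is admissible for every
$e\in\binom Wk$, so $A(e)\subset A_{V_j,W,2K}(e)$. Thus a conflict of $A$ inside $W$
is a conflict of $A_{V_j,W,2K}$ with the same core. Summing \eqref{eq:nu} over the
choices of $W$ and using \eqref{eq:flat}, we get
$$\Ex\,\nu(G,A)\le\binom{4h}h(8K)^r\cdot2\eta N .$$

By Lemma \ref{lem:prune} there is a random good template $A'$ with $G\in\ang{A'}$ and
$$\Ex\Ent(A')\ge\pi N-O(K^r\eta N)\ge\pi_nN-O(D\log^rn),$$
where we used $\pi_nN\le\pi N+D$ from \eqref{eq:sandwich}. If $B'$ is large enough,
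some outcome contradicts the definition of $\mathcal B$.
\end{proof}

\begin{proof}[Proof of part (ii)]
Put $Z=|\cP_n|$, and let $\mathcal A$ be the set of templates to be counted. By
\eqref{eq:sandwich}, every $A\in\mathcal A$ satisfies $2^{-2D}Z\le|\ang A|\le Z$.
Let the distance between two templates be the number of $k$-sets at which their
lists differ. If $A,A'\in\mathcal A$ are at distance $\delta$, then
$$\frac{|\ang A\cap\ang{A'}|^2}{|\ang A|\,|\ang{A'}|}
=\prod_e\frac{|A(e)\cap A'(e)|^2}{|A(e)|\,|A'(e)|}\le(1-1/c)^\delta\le2^{-\delta/c}.$$
So $|\ang A\cap\ang{A'}|\le2^{-4D-4}Z$ whenever $\delta\ge\delta_0:=\lceil2c(4D+4)\rceil$.

Suppose that $s=\lceil2^{2D+1}\rceil\le2^{2D+2}$ members of $\mathcal A$ have pairwise
distances at least $\delta_0$. By inclusion and exclusion, together they contain at
least
$$s\,2^{-2D}Z-\tfrac12s^2\,2^{-4D-4}Z\ge\tfrac32Z$$
members of $\cP_n$, which is impossible. Hence a maximal subfamily with pairwise
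distances at least $\delta_0$ has fewer than $s$ members, and every template in
$\mathcal A$ is within distance $\delta_0$ of one of them. It follows that
$|\mathcal A|\le s(2^cN+1)^{\delta_0}=2^{O(D\log n)}$.
\end{proof}

\subsection{Proof of the Main Lemma}\label{sec:mainlemma}
We propose random changes to $X$, and then construct a legal map that accepts
nearly all of them. Every conflict that the proposals would create must cause a
rejection.

Write $S_e=S_e(p_e,K)$. As a function of $X$ and the lists $S_e$, fix a family
$\mathcal M$ of $\nu(X,A)$ conflicts with disjoint cores. Independently of
everything so far, choose a uniformly random subset $R\subset E$ and independent
variables $\xi_e\in C\cup\{*\}$ with $\Prob[\xi_e=a]=1/(2K)$ for each $a\in C$. The
{\bf proposal} at $e$ is
$$Z_e=\begin{cases}\xi_e&\text{if }\xi_e\in S_e,\\ *&\text{otherwise.}\end{cases}$$
The proposals are independent of each other and of $(X,R)$, and
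\begin{equation}\label{eq:z}
z_e(a):=\Prob[Z_e=a]=\frac{\min\{1,Kp_e(a)\}}{2K}\le\frac{p_e(a)}2\qquad(a\in C).
\end{equation}

Call $\varphi\in\mathcal M$ {\bf selected} if $R\cap\dom\varphi$ is exactly its core
and $\xi_e=\varphi(e)$ for every $e$ in the core. On the core we have
$\varphi(e)\in A(e)\setminus\{X(e)\}\subset S_e$, so a selected conflict satisfies
$Z_e=\varphi(e)$ there. Given $X$ and the lists, each member of $\mathcal M$ is
selected with probability at least $2^{-r}(2K)^{-r}$. Therefore
\begin{equation}\label{eq:selected}
\Ex\,\#\{\text{selected conflicts}\}\ge(4K)^{-r}\,\Ex\,\nu(X,A).
\end{equation}

Next, condition on $R=\{e_1,\dots,e_l\}$. We construct a map $X':E\to C$ that agrees
with $X$ outside $R$, by defining $X'(e_1),\dots,X'(e_l)$ in turn. At $e=e_i$, put
$J=(E\setminus R)\cup\{e_1,\dots,e_{i-1}\}$. For each $x\in C^J$ of positive
probability, let $Q_x$ be the distribution of $X(e)$ given $X|_J=x$, and let
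$q'=Q_x$ for the value $x=X'|_J$ already constructed. Using fresh randomness, we
proceed as follows.
\begin{itemize}
\item If $Z_e=a\in C$, then with probability $\min\{1,q'(a)/z_e(a)\}$ we
{\bf accept} the proposal and set $X'(e)=a$. Otherwise we {\bf reject} it.
\item If $Z_e=*$, or the proposal is rejected, we draw $X'(e)$ from the distribution
proportional to $(q'(a)-z_e(a))_+$. The sum of these weights is at least $1/2$ by
\eqref{eq:z}.
\end{itemize}
The proposal $Z_e$ is independent of everything used in the construction before
this step. So, given the earlier steps, the color $a$ is accepted with probability
$\min\{z_e(a),q'(a)\}$. The second rule is then used with probability
$\sum_a(q'(a)-z_e(a))_+$, and hence $X'(e)$ has distribution $q'$. By induction,
$X'|_J$ has the same distribution as $X|_J$ at every step. In particular, $q'$ is
always defined and $X'$ is legal, with probability one.

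Given the earlier steps, the probability of a rejection at $e$ is
$\sum_a(z_e(a)-q'(a))_+$. The random distribution $q'$ has the same law as
$\Ex[\,q_e\mid X|_J\,]$, because $J\subset E\setminus\{e\}$. By \eqref{eq:z}, Jensen's
inequality and Lemma \ref{lem:hell},
$$\Prob[\text{rejection at }e\mid R]\le\Ex\sum_a\bigl(p_e(a)/2-q_e(a)\bigr)_+
\le\Ex\,d(p_e,q_e).$$
Summing over $e$, we find
\begin{equation}\label{eq:rejected}
\Ex\,\#\{\text{rejections}\}\le\sum_{e\in E}\Ex\,d(p_e,q_e).
\end{equation}

Finally, let $\varphi$ be a selected conflict. The elements of $\dom\varphi$ outside
its core are not in $R$, so $X'=X=\varphi$ on them. If all proposals on the core were
accepted, then $X'$ would extend $\varphi$ and would not be legal. So the core of
every selected conflict contains a rejection. The cores are disjoint, so there are
at least as many rejections as selected conflicts. Comparing \eqref{eq:selected}
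with \eqref{eq:rejected} proves the lemma.\qed

\section{Proof of the Lower Bounds}

We now prove Proposition \ref{prop:sharp}. Two $k$-sets are {\bf adjacent} if they
share exactly $k-1$ vertices.

\subsection{Ordinary hypergraphs}
We place a sparse hypergraph inside one part of a dense construction without
raising its Lagrangian. This device goes back to Frankl and R\"odl \cite{FR}. For
$k=3$, Liu and Mubayi \cite{LM} used the same dense construction, with two Steiner
triple systems inserted, to show that $4/9$ is not a jump.

Let $k\ge3$ and $\lambda=\max_{0\le y\le1}ky^{k-1}(1-y)=(1-1/k)^{k-1}$. Let
$\mathcal C$ be the class of $k$-graphs in which all adjacent pairs of edges can be
destroyed by deleting at most one vertex. This class is closed under taking
subgraphs. A $k$-graph outside $\mathcal C$ has an induced subgraph outside
$\mathcal C$ on at most $h_0=(k+1)(k+2)$ vertices: take one adjacent pair of edges
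and, for each of its $k+1$ vertices, an adjacent pair avoiding that vertex.

Call a vertex set $U$ of a $k$-graph $G$ {\bf bad} if $|U|\le h_0$, any two vertices
of $U$ lie in a common edge of $G$, and $G[U]\notin\mathcal C$. Let $\cH$ consist of
the $k$-graphs on at most $h_0+(k-2)\binom{h_0}2$ vertices that have a bad set. Then
$G$ is $\cH$-free if and only if it has no bad set. In particular, all members of
$\mathcal C$ are $\cH$-free. A bad set in a blow-up of $G$ has at most one vertex in
each class and projects to a bad set of $G$. So $\cH$ is blow-up invariant.

\begin{claim}\label{cl:lagrangian}
$\ex(n,\cH)\le\lambda n^k/k!$.
\end{claim}

\begin{proof}
Let $G$ be $\cH$-free. Choose a distribution $\mu$ on its vertices that maximizes the
probability $f(\mu)$ that $k$ independent samples form an edge, and subject to this
has minimal support. Comparison with the uniform distribution shows that it suffices
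to prove $f(\mu)\le\lambda$. Any two vertices of the support lie in a common edge
inside the support. Otherwise $f$ would be affine in a transfer of mass between
them, and one of them could be removed from the support. As $G$ has no bad set, the
support induces a member of $\mathcal C$.

Let $v$ be a vertex of the support whose deletion destroys all adjacent pairs in it,
and put $y=1-\mu(v)$. We may assume $y>0$. Let $Y_1,\dots,Y_k$ be independent samples
from the distribution $\sigma$ obtained by conditioning $\mu$ to avoid $v$. Let
$\theta$ be the probability that $Y_1,\dots,Y_{k-1}$ are distinct and $Y_k=Y_1$. The
$\binom k2$ events that exactly one given pair of samples coincides are disjoint, and
each has probability $\theta$. Since $k\ge3$, it follows that $\theta\le1/k$, and that
$Y_1,\dots,Y_{k-1}$ are distinct with probability at most $1-\theta$. Summing over
ordered edges $(u_1,\dots,u_k)$ inside the support of $\sigma$, and using
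$2\sigma(u_1)\sigma(u_k)\le\sigma(u_1)^2+\sigma(u_k)^2$ and symmetry, we get
$$f(\sigma)=\sum\sigma(u_1)\cdots\sigma(u_k)
\le\sum\sigma(u_1)^2\sigma(u_2)\cdots\sigma(u_{k-1})\le\theta .$$
The last step holds because $u_1,\dots,u_{k-1}$ determine $u_k$. Hence
$$f(\mu)\le ky^{k-1}(1-y)(1-\theta)+y^k\theta .$$
The right side is affine in $\theta\in[0,1/k]$. At $\theta=0$ it is at most
$\lambda$. At $\theta=1/k$, with $\beta=1-1/(k(k-1))$, it equals
$$(k-1)y^{k-1}(1-\beta y)\le\frac{k-1}k\,\beta^{-(k-1)}\lambda\le\lambda,$$
since $\beta^{k-1}\ge1-1/k$ by Bernoulli's inequality.
\end{proof}

Now split $[n]=V\cup W$ with $|V|=\lceil n/k\rceil$. Take all $k$-sets with exactly
one vertex in $V$, together with any family of pairwise non-adjacent $k$-subsets of
$W$. The result is a blow-up of a member of $\mathcal C$, so all its subgraphs are
$\cH$-free. There are $\lambda n^k/k!-O(n^{k-1})$ sets of the first kind, so the
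Tur\'an density of $\cH$ is $\lambda$.

To count the families inside $W$, choose $s=\lfloor\varepsilon n^{k-1}\rfloor$ sets one
at a time, where $\varepsilon=\varepsilon(k)>0$ is small. Each choice excludes at most
$kn$ sets, so each step has at least $\frac12\binom{|W|}k$ options. This gives at least
$\bigl(\binom{|W|}k/(2s)\bigr)^s=2^{\Omega(n^{k-1}\log n)}$ families. The number of
$\cH$-free $k$-graphs on $[n]$ is therefore at least
$2^{\lambda n^k/k!+\Omega(n^{k-1}\log n)}$. With Claim \ref{cl:lagrangian}, this proves
part (i).\qed

\subsection{Colored hypergraphs}
Let $C=\{0,1,2\}$. Define $\cP$ by the following rule: if two adjacent $k$-sets have
color $2$, then all other $k$-subsets of their union have color $0$. This property is
finitely defined, with $r=3$. The template with all lists equal to $\{0,1\}$ is good,
so $\pi_n\ge1$.

For the reverse inequality, let $A$ be a good template on $[n]$. Put
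$F=\{e:2\in A(e)\}$ and $F'=\{e:A(e)=\{0\}\}$, so that $\Ent(A)\le N+|F|-|F'|$. For a
$(k-2)$-set $Q$, let $F_Q$ and $F'_Q$ be the link graphs of $Q$ in $F$ and $F'$, and
let $d_v$ be the degree of $v$ in $F_Q$. Any two neighbors of a vertex in $F_Q$ are
joined in $F'_Q$. So the degree of $v$ in $F'_Q$ is at least $d_u-1$ for every
$F_Q$-neighbor $u$ of $v$. Averaging over these neighbors and summing over $v$ gives
$$2|F'_Q|\ge\sum_{uv\in F_Q}\Bigl(\frac{d_u}{d_v}+\frac{d_v}{d_u}\Bigr)-n\ge2|F_Q|-n .$$
Summing over $Q$ yields $|F|-|F'|\le O(n^{k-1})$. Thus $\pi_n=1+O(1/n)$.

To construct many members of $\cP_n$, take $k$ disjoint sets of $w=\lfloor n/k\rfloor$
vertices each, and let $s=\lfloor w^{k-1}\log n/(2k^2)\rfloor$. Two distinct random
transversals of these sets are adjacent with probability
$k(w-1)/(w^k-1)\le k/w^{k-1}$. By Markov's inequality, at least half of all families
of $s$ transversals have at most $ks^2/w^{k-1}$ adjacent pairs. Give color $2$ to the
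members of such a family. For each adjacent pair in it, give color $0$ to the other
$k-1$ sets of size $k$ in their union; these are not transversals. Color all
remaining $k$-sets with $0$ or $1$ arbitrarily. The resulting $(k,C)$-graphs are
distinct members of $\cP_n$, so
$$\log|\cP_n|\ge\log\binom{w^k}s-1+N-s-\frac{k^2s^2}{w^{k-1}}
\ge N+\Bigl(\frac12-o(1)\Bigr)s\log n .$$
Since $s\log n=\Theta(n^{k-1}\log^2n)$ and $\pi_nN=N+O(n^{k-1})$, part (ii)
follows.\qed

\end{document}
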